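# Complete Kähler–Ricci flows are determined by their initial currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete Kähler–Ricci flow on $M\times(0,T)$ has an initial trace, a closed positive current with zero Lelong numbers, and that this current determines the flow. No curvature, growth, symmetry or cohomological assumption is made. As a consequence, every complete Kähler–Ricci flow coming out of a Kähler cone is the self-similar expander on the canonical model of the cone. We also construct the flow, with scale-invariant estimates, from all data bi-Lipschitz to such a cone or expander. Finally, we classify all complete flows on the ball and on other negatively curved Kähler manifolds.

## 1. Introduction

Let $M$ be a connected complex manifold of dimension $n$, and write $dd^c=i\partial\bar\partial$. A *complete flow* is a smooth family of complete Kähler metrics $\omega(t)$, $0<t<T$, with $\partial_t\omega=-\operatorname{Ric}(\omega)$. Nothing is assumed about its curvature or its behaviour as $t\to0$.

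### Previous results

**Smooth initial data.** Uniqueness of complete Ricci flows is known for bounded curvature (Chen–Zhu [CZ]), for curvature bounded by $C/t$ (Lee [Le]), and unconditionally on surfaces (Topping [To]). B.-L. Chen [Ch] and Huang–Peng [HP] prove it under hypotheses on the initial metric alone. The recent preprint [SU] announces strong uniqueness for instantaneously complete Chern–Ricci flows. I have not had access to its text. I treat the case of a smooth initial metric, attained smoothly, as due to [SU], and claim no novelty for that case.

**Singular initial data.** On compact Kähler manifolds, the flow from a current with zero Lelong numbers exists (Guedj–Zeriahi [GZ]) and is unique (Di Nezza–Lu [DL]). On noncompact manifolds, Topping–Yin [TY] settled the case $n=1$. As they point out, uniqueness for weakly attained data is not contained in the smooth theory, even when the datum is smooth.

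**Cones.** Conlon–Deruelle [CD] and Conlon–Deruelle–Sun [CDS] classified asymptotically conical gradient Kähler–Ricci expanders. The question whether *every* Kähler–Ricci flow out of a cone is such an expander goes back to the work of Feldman–Ilmanen–Knopf [FIK]. L. Chen [C1] proved that it is, assuming that the flow:

- lives on the manifold of a given expander and is $dd^c$-cohomologous to it;
- is invariant under the Reeb field;
- has bounded curvature on compact time intervals, with $|\operatorname{Ric}|\le C/t$.

In [C2], the starting point of this paper, he constructs flows from Reeb-invariant data that are close to the cone and satisfy derivative bounds of all orders. He proves uniqueness among invariant flows comparable to the expander, and relates their long-time profiles to the spatial profiles of the data. See [CHL] for compact spaces with conical singularities.

### New results

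**Theorem A.** *Let $M$ be any complex manifold.*

1. *Every complete flow on $M$ converges weakly, as $t\to0$, to a closed positive $(1,1)$-current with zero Lelong numbers. We call this current its* trace.
2. *Two complete flows on $M$ with the same trace coincide on their common interval of existence.*

Let $(\mathcal C,\omega_{\mathcal C})$ be a Kähler cone of dimension $n\ge2$ over a compact connected smooth link, with $\omega_{\mathcal C}=dd^c(r^2/2)$. With its apex $o$ included, $\mathcal C$ is a normal affine variety. A flow on $M$ *comes out of $\mathcal C$* if there is a proper holomorphic map $\pi:M\to\mathcal C$, biholomorphic over $\mathcal C\setminus\{o\}$, such that $\omega(t)\to\pi^*\omega_{\mathcal C}$ weakly on $M\setminus\pi^{-1}(o)$.

**Theorem B.** *A complete flow coming out of $\mathcal C$ exists if and only if the canonical model of $\mathcal C$ is smooth. Every such flow lives on the canonical model and equals the self-similar flow $\omega_E(t)$ of the asymptotically conical expander.*

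The next theorem needs neither smallness nor symmetry.

**Theorem C.** *Let $\hat\omega(t)$, $0<t<\infty$, be a complete flow with $|\operatorname{Rm}|\le\Gamma/t$, injectivity radius at least $\sqrt t/\Gamma$, and trace $\hat S$. Let $S$ be a closed $(1,1)$-current with $\Lambda^{-1}\hat S\le S\le\Lambda\hat S$. Then $S$ is the trace of a unique complete flow on $(0,\infty)$, and*
$$C^{-1}\hat\omega(t)\le\omega(t)\le C\hat\omega(t),\qquad |\hat\nabla^k\omega(t)|_{\hat\omega(t)}\le C_kt^{-k/2}.$$
*The constants depend only on $n,\Gamma,\Lambda$ and $k$.*

This applies to $\hat\omega(t)=\omega_E(\tau+t)$ for every $\tau\ge0$. Write $\omega_E(t)=t\Phi_t^*\omega_E(1)$, where the $\Phi_t$ are the soliton biholomorphisms. Dilations act on flows and on currents by
$$\omega^\lambda(t)=\lambda\Phi_\lambda^*\omega(t/\lambda),\qquad S^\lambda=\lambda\Phi_\lambda^*S.$$

**Corollary D.**

1. *The trace is a dilation-equivariant bijection from flows uniformly bi-Lipschitz to $\omega_E(t)$ onto closed currents bi-Lipschitz to $\pi^*\omega_{\mathcal C}$. In particular, $\omega^\lambda=\omega$ if and only if $S^\lambda=S$.*
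2. *Let $\omega_0$ be any Kähler metric bi-Lipschitz to $\omega_E(1)$. Its complete flow is immortal and uniformly bi-Lipschitz to $\omega_E(1+t)$. For $\lambda_j\to0$, the flows $\omega^{\lambda_j}$ converge locally smoothly if and only if the currents $\omega_0^{\lambda_j}$ converge weakly. The limit flow is then the flow of the limit current.*

Finally, on a large class of manifolds the necessary condition in Theorem A(1) is also sufficient.

**Theorem E.** *Let $(M,\chi)$ be a complete Kähler manifold with Stein universal cover and holomorphic sectional curvature at most $-\kappa\le0$. Let $a\ge0$ with $a+\kappa>0$. Every closed current $S\ge a\chi$ with zero Lelong numbers is the trace of a unique complete flow on $(0,\infty)$.*

*If $\kappa>0$, the trace is therefore a bijection from immortal complete flows onto closed positive $(1,1)$-currents with zero Lelong numbers, and every complete flow extends to an immortal one.*

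The case $\kappa>0$ includes the ball, all bounded symmetric domains, and their smooth quotients. The case $\kappa=0$ includes $\mathbb C^n$. The current may grow arbitrarily fast at infinity. For earlier existence results from incomplete or degenerate data, see [GLS, HLT, CL].

### The main idea

The difference of two flow potentials is a subsolution of the heat equation. Without a growth bound, this gives no information. By contrast, comparing a complete flow with *one step of the implicit Euler scheme* gives a superlinear differential inequality, which needs no growth bound. We average the competing flow in time against Beta distributions to obtain a discrete subsolution, and then iterate the one-step comparison. Each step uses only a compact region of space-time away from $t=0$. This is why weak convergence of the initial data suffices.

We freely use standard facts about plurisubharmonic (psh) functions and positive currents from [De, Hö]. We also use the interior estimates of [SW]: a flow uniformly equivalent to the Euclidean metric on a parabolic cylinder has all derivatives bounded on smaller cylinders.

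## 2. Preliminaries

Put $\Delta=\operatorname{tr}_\omega dd^c$, $\Box=\partial_t-\Delta$ and $R=\operatorname{tr}_\omega\operatorname{Ric}(\omega)$. For the underlying Riemannian metric, $\partial_tg=-\operatorname{Ric}_g$ and $\Delta=\frac12\Delta_g$.

### Potentials

Fix a smooth volume form $\Omega$ and put $\operatorname{Ric}\Omega=-dd^c\log\Omega$. For a smooth closed real $(1,1)$-form $\theta$, put $\theta_t=\theta-t\operatorname{Ric}\Omega$. A smooth function $\psi$ on $M\times(0,T)$ is a *$\theta$-subsolution* if
$$\theta_t+dd^c\psi>0,\qquad \dot\psi\le\log\frac{(\theta_t+dd^c\psi)^n}{\Omega}.$$
It is a *$\theta$-solution* if equality holds.

Every flow has the form $\omega=\theta_t+dd^c\varphi$ for a $\theta$-solution $\varphi$. Indeed, fix $t_*\in(0,T)$ and take
$$\theta=\omega(t_*)+t_*\operatorname{Ric}\Omega,\qquad \varphi(t)=\int_{t_*}^t\log\frac{\omega(s)^n}{\Omega}\,ds.$$
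In a coordinate ball, adding to $\varphi$ a smooth function affine in $t$ gives a *local potential* $u$ with
$$\omega=dd^cu,\qquad \dot u=\log\det(u_{j\bar k}).$$

### Maximum principles

The next lemma uses Perelman's distance estimate [Pe, Lemma 8.3], as in [Ch].

**Lemma 1.** *Let $\omega(t)$ be a smooth complete flow on a compact time interval $I\subset[0,\infty)$.*

(a) *For each compact $K\subset M$ and each $\varepsilon>0$ there is a compact $K'\supset K$ with the following property. Suppose $[a,b]\subset I$, $V$ is smooth, and $\Box V\le-V^2$ at all points of $K'\times[a,b]$ where $V>0$. Then $V(b)\le(b-a)^{-1}+\varepsilon$ on $K$.*

(b) *Suppose $w$ is smooth and bounded above on $M\times I$, $w\le0$ at the initial time, and $\Box w\le0$ wherever $w>0$. Then $w\le0$.*

*Proof.* Fix $p\in M$ and put $d(x,t)=d_{g(t)}(p,x)$. By completeness, $d$ is continuous and proper on $M\times I$. In particular, $\operatorname{Ric}$ is bounded on $\{d\le1\}$.

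Suppose $d(x_0,t_0)>1$. Let $\gamma$ be a unit-speed minimizing $g(t_0)$-geodesic from $p$ to $x_0$, and let $P_s$ be parallel transport from $x_0$ to $\gamma(s)$. Define $\tilde d(\exp_{x_0}v,t)$ to be the $g(t)$-length of the curve
$$s\mapsto\exp_{\gamma(s)}\big(\min(s,1)P_sv\big).$$
Near $(x_0,t_0)$, the function $\tilde d$ is smooth and $\tilde d\ge d$. At that point $\tilde d=d$ and $|\nabla\tilde d|=1$, and the second variation formula gives
$$\Box\tilde d=-\frac{2n-1}2-\frac12\int_0^1(1-s^2)\operatorname{Ric}(\gamma',\gamma')\,ds\ge-A,$$
where $A>0$ is independent of $(x_0,t_0)$.

Put $\rho=d+At$ and $\rho_0=2+A\max I$. If $F$ is smooth, nondecreasing and constant on $[0,\rho_0]$, then
$$\Box F(\rho)\ge-\tfrac12F''(\rho)$$
in the sense of smooth upper barriers. This suffices for the maximum principle.

(a) Choose a smooth nondecreasing $G:[0,1)\to(0,\infty)$ that is constant on $[0,\frac12]$ and is a multiple of $(1-s)^{-2}$ near $1$. After multiplying by a large constant, $G''\le G^2$. Choose $L\ge2\rho_0$ so large that $\rho\le L/2$ on $K\times I$ and $G(0)L^{-2}\le\varepsilon$. Let $K'$ be the projection of $\{\rho\le L\}$ to $M$.

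The function
$$W=(t-a)^{-1}+L^{-2}G(\rho/L)$$
satisfies $\Box W\ge-W^2$ and blows up as $t\to a$ or $\rho\to L$. At a positive maximum of $V-W$ we would have $0\le\Box(V-W)\le W^2-V^2<0$. Hence $V\le W$, which proves (a).

(b) Choose $F\ge0$ as above with $F''\le1$ and $F\to\infty$. Then $\Box(F(\rho)+t)\ge\frac12$, so $w-\varepsilon(F(\rho)+t)$ has no positive maximum. Let $\varepsilon\to0$. ∎

Since $\Box R\ge R^2/n$, part (a) applied to $V=-R/n$ gives B.-L. Chen's bound $R\ge-n/t$. Thus the potential of a complete flow satisfies $\ddot\varphi=-R\le n/t$. Taylor's formula gives
$$\varphi(a)\le\varphi(t)-(t-a)\dot\varphi(t)+n(t-a)\qquad(0<a\le t<T).\tag{1}$$
The same holds for local potentials.

## 3. The initial trace

**Proposition 2.** *Let $\varphi$ be the potential of a complete flow. As $t\to0$, $\varphi(t)$ converges pointwise and in $L^1_{\rm loc}$ to a $\theta$-psh function $\varphi_0$ with zero Lelong numbers. Moreover,*
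$$\varphi_0\le\varphi(t)-t\dot\varphi(t)+nt.\tag{2}$$

*Proof.* Work with a local potential $u$ on a relatively compact coordinate ball $B=\{|z|<2\}$. From $\ddot u\le n/t$ we get $\dot u\ge n\log t-C$ for $t\le t_*$. Hence
$$u(t)-n(t\log t-t)+Ct$$
decreases as $t\downarrow0$. Its limit $u_0$ is either psh or identically $-\infty$. After subtracting a constant, we may assume $u\le-1$ on $B\times(0,t_*]$.

Let $\zeta\in C_c^\infty(B)$ be nonnegative with $\int\zeta=1$. The arithmetic–geometric mean inequality and Jensen's inequality give
$$\frac d{dt}\int\zeta u\le n\log\Big(\frac1n\int u\sum_j\zeta_{j\bar j}\Big).\tag{3}$$
By $L^1_{\rm loc}$ compactness, negative psh functions on $B$ satisfy $\int_{\operatorname{supp}\zeta}|u|\le C\int\zeta|u|$. So $m=-\int\zeta u\ge1$ satisfies
$$-\dot m\le n\log(Cm)\le C'm.$$
Thus $m$ stays bounded as $t\to0$. Hence $u_0$ is psh, and the convergence holds in $L^1_{\rm loc}$. Inequality (2) follows from (1).

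Suppose $u_0$ has a positive Lelong number at the centre of the chart. Then $u_0\le\gamma\log|z|^2+C$ on $\{|z|\le1\}$, for some $\gamma\in(0,1]$ and $C>0$. Put $t_1=\min(t_*,\gamma/2n)$ and
$$W_\varepsilon=(\gamma-nt)\log(|z|^2+\varepsilon)+C+1+t.$$
For $t\le t_1$,
$$\log\det\big((W_\varepsilon)_{j\bar k}\big)\le-n\log(|z|^2+\varepsilon)<\dot W_\varepsilon.$$
We have $u<W_\varepsilon$ on $\{|z|=1\}$. By Hartogs' lemma, $u(\delta)<W_\varepsilon(\delta)$ on $\{|z|\le1\}$ for small $\delta$. The maximum principle gives $u(0,t_1)\le W_\varepsilon(0,t_1)$. The right side tends to $-\infty$ as $\varepsilon\to0$, a contradiction. ∎

This proves Theorem A(1), with trace $S=\theta+dd^c\varphi_0$.

## 4. Comparison and uniqueness

**Theorem 3.** *Let $\varphi$ be a $\theta$-solution on $M\times(0,T)$ whose metrics are complete. Let $\psi$ be any $\theta$-subsolution such that $\psi(t)\to\psi_0$ in $L^1_{\rm loc}$ as $t\to0$, with $\psi_0\le\varphi_0$ almost everywhere. Then $\psi\le\varphi$.*

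Throughout the proof, $\Box$ refers to $\omega=\theta_t+dd^c\varphi$.

### One implicit Euler step

**Lemma 4.** *Fix $0<h<T'<T$ and a compact $K\subset M$. There is a compact $K'\subset M$ with the following property. Let $0<a\le T'-h$ and $c\ge0$. Let $\alpha,\beta\in C^\infty(M)$ satisfy*
$$\theta_a+dd^c\alpha\ge0,\qquad \eta:=\theta_{a+h}+dd^c\beta>0,\qquad \log\frac{\eta^n}\Omega\ge\frac{\beta-\alpha}h-c.\tag{4}$$
*Suppose also that*
$$\alpha\le\varphi(t)-(t-a)\dot\varphi(t)+2n(t-a)\quad\text{on }K'\times[a+\tfrac h2,a+h].\tag{5}$$
*Then $\beta\le\varphi(a+h)+(6n+c)h$ on $K$.*

*Proof.* Take $K'$ from Lemma 1(a) with $I=[h/2,T']$ and $\varepsilon=1/h$. Note that $K'$ does not depend on $a$. For $s=t-a\in[h/2,h]$, define
$$v=\frac{\beta-\alpha}h-\frac{\varphi-\alpha}s,\qquad y=\frac{\varphi-\alpha}s-\dot\varphi+2n,\qquad \xi=\frac{v-3n-c}n.$$
By (5), $y\ge0$ on $K'$. We have $\dot v=(y-2n)/s$. In $dd^cv$ the terms involving $\operatorname{Ric}\Omega$ cancel, leaving
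$$dd^cv=\frac\eta h-\frac\omega s+\Big(\frac1s-\frac1h\Big)(\theta_a+dd^c\alpha)\ge\frac\eta h-\frac\omega s.$$

By (4),
$$\log\frac{\eta^n}{\omega^n}\ge v+y-2n-c=n(1+\xi)+y.$$
The arithmetic–geometric mean inequality therefore gives
$$\operatorname{tr}_\omega\eta\ge ne^{1+\xi}e^{y/n}\ge e^{1+\xi}(n+y).$$
At points of $K'$ where $\xi>0$, it follows that
$$\Box v\le\frac{y-n}s-\frac{e^{1+\xi}(n+y)}h\le\frac{(2-e^{1+\xi})y-ne^{1+\xi}}h\le-\frac{n\xi^2}h.$$

So $V=\xi/h$ satisfies $\Box V\le-V^2$ at those points. Lemma 1(a) on $[a+h/2,a+h]$ gives $\xi\le3$ on $K$ at time $a+h$, that is, $v\le6n+c$. At that time $v=(\beta-\varphi(a+h))/h$. ∎

### Proof of Theorem 3

Fix $0<t_1<\ell<T'<T$, and put
$$c=-n\log(1-t_1/\ell),\qquad C_0=6n+c.$$

**Step 1: time averages form a discrete subsolution.** Let $N$ be a large integer and put $h=\ell/(N+1)$. For $1\le k\le N$, define probability densities on $[0,1]$ by
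$$p_k(\sigma)=\frac{N!}{(k-1)!(N-k)!}\,\sigma^{k-1}(1-\sigma)^{N-k},$$
$$q_k(\sigma)=(N+1)\binom N{k-1}\sigma^{k-1}(1-\sigma)^{N-k+1}.$$
The density $p_k$ has mean $k/(N+1)$ and variance at most $1/N$. With $p_0=0$, direct calculation gives
$$q_k'=(N+1)(p_{k-1}-p_k),\qquad p_k\ge(1-\sigma)p_k=\Big(1-\frac k{N+1}\Big)q_k.\tag{6}$$
The endpoint values of every $q_k$ vanish, except that $q_1(0)=N+1$.

For $0<\delta<T'-\ell$, set
$$\alpha_0=\psi(\delta),\qquad \alpha_k=\int_0^1p_k(\sigma)\,\psi(\delta+\ell\sigma)\,d\sigma.$$
Integration by parts gives
$$\int_0^1q_k(\sigma)\,\dot\psi(\delta+\ell\sigma)\,d\sigma=\frac{\alpha_k-\alpha_{k-1}}h.$$

Write $\omega_\psi=\theta_t+dd^c\psi$, and suppose $kh\le t_1$. Since $\theta_t$ is affine in $t$, (6) gives
$$\eta_k:=\theta_{\delta+kh}+dd^c\alpha_k=\int_0^1p_k\,\omega_\psi(\delta+\ell\sigma)\,d\sigma\ge e^{-c/n}\int_0^1q_k\,\omega_\psi(\delta+\ell\sigma)\,d\sigma.$$
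Concavity of $\log\det$ and the subsolution inequality now yield
$$\log\frac{\eta_k^n}\Omega\ge\frac{\alpha_k-\alpha_{k-1}}h-c.$$
So the pair $(\alpha_{k-1},\alpha_k)$ satisfies (4) with $a=\delta+(k-1)h$.

**Step 2: iteration.** Fix a compact set $K$ and an integer $m\ge1$ with $mh\le t_1$. Put $K_m=K$, and define $K_{k-1}=(K_k)'$ by Lemma 4. These sets do not depend on $\delta$.

The function
$$F(x)=\min_{h/2\le t\le T'}(\varphi-t\dot\varphi+nt)(x,t)$$
is continuous. By (2), $F\ge\varphi_0\ge\psi_0$. Hartogs' lemma [Hö, Theorem 3.2.13] therefore gives $\psi(\delta)\le F+nh/4$ on $K_0$ for small $\delta$. On $K_0\times[\delta+h/2,\delta+h]$ we have
$$\varphi-(t-\delta)\dot\varphi+2n(t-\delta)\ge F+\frac{nh}2+\delta(\dot\varphi-n).$$
Since $\dot\varphi$ is bounded on $K_0\times[h/2,T']$, the function $\alpha_0$ satisfies (5) with $a=\delta$ once $\delta$ is small.

For such $\delta$ we claim that
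$$\alpha_k\le\varphi(\delta+kh)+C_0kh\quad\text{on }K_k,\qquad 1\le k\le m.\tag{7}$$
For $k=1$ this is Lemma 4. Suppose it holds for $k-1$, and subtract $C_0(k-1)h$ from both $\alpha_{k-1}$ and $\alpha_k$. The new pair still satisfies (4), and it satisfies (5) by (1). Lemma 4 gives (7).

**Step 3: passage to the limit.** The map $t\mapsto\psi(t)$ is continuous from $[0,T']$ to $L^1(K)$. Letting $\delta\to0$ in (7) gives
$$\int_0^1p_m(\sigma)\,\psi(\ell\sigma)\,d\sigma\le\varphi(mh)+C_0mh\quad\text{a.e. on }K.$$
Now let $N\to\infty$ with $mh\to t\in(0,t_1]$. The measures $p_m\,d\sigma$ converge to the Dirac mass at $t/\ell$. Since $K$ is arbitrary and $C_0$ does not depend on it,
$$w:=\psi-\varphi\le C_0t\quad\text{on }M\times(0,t_1].$$

We also have
$$\dot w\le\log\frac{(\omega+dd^cw)^n}{\omega^n}\le\Delta w.$$
For $0<a<t_1$, Lemma 1(b) applied to $w-C_0a$ gives $w\le C_0a$ on $M\times[a,t_1]$. Let $a\to0$. Since $t_1<T$ was arbitrary, $w\le0$. ∎

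### Proof of Theorem A(2)

Using the same $\Omega$, write the two flows as $\theta_t+dd^c\varphi$ and $\theta'_t+dd^c\varphi'$. Equality of the traces means
$$dd^c(\varphi_0-\varphi_0')=\theta'-\theta.$$
By elliptic regularity, $\varphi_0-\varphi_0'$ agrees almost everywhere with a smooth function $f$. Then $\varphi'+f$ is a $\theta$-solution that represents the second flow and has initial value $\varphi_0$. Theorem 3, applied in both directions, gives $\varphi=\varphi'+f$. ∎

**Corollary 5.** *Let $\omega_1,\omega_2$ be flows that are smooth on $M\times[0,T)$. If $\omega_2$ is complete and $\omega_1(0)\le\omega_2(0)$, then $\int_0^t\log(\omega_1^n/\omega_2^n)\,ds\le0$.*

*Proof.* Take $\theta=\omega_2(0)$ and $\varphi_i=\int_0^t\log(\omega_i^n/\Omega)\,ds$. Then $\varphi_2$ is a solution. Since $\theta_t+dd^c\varphi_1\ge\omega_1(t)$, the function $\varphi_1$ is a subsolution. Apply Theorem 3. ∎

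## 5. Flows out of cones: proof of Theorem B

We use the following result of [CD, CDS]. If the canonical model of $\mathcal C$ is smooth, then it carries a complete asymptotically conical gradient expander, whose flow $\omega_E(t)$ converges to $\pi^*\omega_{\mathcal C}$ locally smoothly away from $\pi^{-1}(o)$. This gives the existence statement.

Now let $\omega(t)$ be any complete flow coming out of $\mathcal C$, with trace $S=\theta+dd^c\varphi_0$. Put $E=\pi^{-1}(o)$. The function $r^2\circ\pi$ is continuous, and it is psh off the analytic set $E$, so it is psh on $M$. We regard
$$\pi^*\omega_{\mathcal C}=dd^c\big(\tfrac12r^2\circ\pi\big)$$
as a current on all of $M$.

The currents $S$ and $\pi^*\omega_{\mathcal C}$ agree off $E$, and both have zero Lelong numbers. A closed positive $(1,1)$-current with zero Lelong numbers puts no mass on a proper analytic subset. This follows from the Skoda–El Mir theorem and the support theorem [De, Chapter III]. Hence $S=\pi^*\omega_{\mathcal C}$ on $M$.

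It follows that $f=\frac12r^2\circ\pi-\varphi_0$ satisfies $dd^cf=\theta$, so $f$ is smooth. Therefore
$$\omega(t)=-t\operatorname{Ric}\Omega+dd^c\big(f+\varphi(t)\big).$$
Thus $K_M$ has a Hermitian metric with positive curvature $\omega(t)/t$, and so $K_M$ is $\pi$-ample. Consequently
$$M=\operatorname{Proj}_{\mathcal C}\bigoplus_{m\ge0}\pi_*\mathcal O(mK_M).$$
This algebra is the same for all resolutions, and its Proj is the canonical model. So the canonical model is smooth and equals $M$.

The argument of the previous paragraphs also shows that $\omega_E(t)$ has trace $\pi^*\omega_{\mathcal C}$. By Theorem A, $\omega(t)=\omega_E(t)$. ∎

## 6. Large data: proofs of Theorem C and Corollary D

Uniqueness follows from Theorem A. We construct the flow in three steps.

### Step 1: an a priori estimate

The device of comparing with rescaled copies of a Type III flow appears, on compact manifolds, in work of Wondo–Zhang [WZ].

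Let $\delta>0$. Let $\omega(0)$ be a smooth Kähler metric whose covariant derivatives with respect to $\hat\omega(\delta)$ are all bounded, and suppose
$$L^{-1}\hat\omega(\delta)\le\omega(0)\le L\hat\omega(\delta).$$
Let $\omega(t)$ be Shi's maximal bounded-curvature solution [Sh]. In this step, constants depend only on $n,\Gamma,L$.

Consider the flows
$$\omega_-(t)=L^{-1}\hat\omega(\delta+Lt),\qquad \omega_+(t)=L\hat\omega(\delta+t/L).$$
By the curvature bound, both are uniformly equivalent to $\hat\omega(\delta+t)$. Put
$$w=\int_0^t\log\frac{\omega^n}{\omega_-^n}\,ds,\qquad Q=\operatorname{tr}_\omega\omega_-.$$
Corollary 5, applied twice, gives
$$0\le w\le\int_0^t\log\frac{\omega_+^n}{\omega_-^n}\,ds\le Ct.$$
Moreover, $dd^cw=\omega-\omega_--(\omega(0)-\omega_-(0))\le\omega-\omega_-$. Hence
$$\Box w\ge-n\log(Q/n)-n+Q\ge Q/2-C.$$
The parabolic Schwarz inequality gives
$$\Box\log Q\le C_1\frac{Q+1}{t+\delta}.$$
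Therefore $H=\log Q-2(C_1+1)\dfrac{w}{t+\delta}$ satisfies
$$\Box H\le\frac{C-Q}{t+\delta}\le\frac{C-e^H}{t+\delta}.$$
The function $H$ is bounded on compact time intervals, and $H(0)\le\log n$. Lemma 1(b) gives $H\le C$. Hence $Q\le C$, that is, $\omega\ge C^{-1}\omega_-$.

Next, $\ddot w=-R(\omega)+R(\omega_-)\le C/t$. So
$$t\dot w=w+\int_0^ts\,\ddot w\,ds\le Ct.$$
This bounds $\omega^n/\omega_-^n$ from above. Together with the lower bound for $\omega$, it gives
$$C^{-1}\hat\omega(\delta+t)\le\omega(t)\le C\hat\omega(\delta+t).\tag{8}$$
Interior estimates at scale $\sqrt t$ give $|\hat\nabla^k\omega(t)|\le C_kt^{-k/2}$ with respect to $\hat\omega(\delta+t)$. In particular, the curvature cannot blow up in finite time, so the flow is immortal.

### Step 2: smoothing the datum

Put $S_1=S-\Lambda^{-1}\hat S$, so that $0\le S_1\le\Lambda\hat S$. We claim that for each $\delta>0$ there is a function $f_\delta$ with $|f_\delta|\le\delta$ such that
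$$\omega_\delta(0):=\Lambda^{-1}\hat\omega(\delta)+S_1+dd^cf_\delta\tag{9}$$
satisfies the hypotheses of Step 1 with $L=L(n,\Gamma,\Lambda)$. The hypotheses of the theorem are scale invariant, so it suffices to treat $\delta=1$. We use Richberg's construction with uniform constants.

By Shi's derivative estimates and the injectivity radius bound, $\hat\omega(1)$ has bounded geometry. Choose holomorphic charts $z_i$ onto $\{|z|<4\}$, with bounded overlap, such that the sets $\{|z_i|<\frac12\}$ cover $M$. We can arrange that in each chart $\hat\omega(1)$ is uniformly equivalent to the Euclidean metric and has a potential with uniformly bounded derivatives of every order.

Extend this potential to a local potential $\hat u(t)$ of $\hat\omega(t)$. For $t\le1$, the eigenvalues of $\hat\omega(t)$ in the chart lie between $C^{-1}t^C$ and $Ct^{-C}$. Hence
$$|\hat u(t)-\hat u_0|\le Ct(1+|\log t|).$$
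In particular, $\hat u_0$ is continuous and uniformly bounded. Let a subscript $\varepsilon$ denote convolution with a radial mollifier. On $\{|z|<3\}$,
$$0\le(\hat u_0)_\varepsilon-\hat u_0\le\mu(\varepsilon):=C\inf_{0<t\le1}\big(t(1+|\log t|)+\varepsilon^2t^{-C}\big),$$
and $\mu(\varepsilon)\to0$ as $\varepsilon\to0$.

Let $v_i$ be a psh potential of $S_1$ in the $i$-th chart. Since $S_1\le\Lambda\hat S$, the function $\Lambda\hat u_0$ is the sum of $v_i$ and another psh function. Hence $v_i$ is continuous, and
$$0\le e_i:=(v_i)_\varepsilon-v_i\le\Lambda\mu(\varepsilon).$$

Given a small $\nu>0$, fix $\varepsilon$ with $\Lambda\mu(\varepsilon)\le\nu/8$. Let $f_1(x)$ be the regularized maximum [De, Lemma I.5.18], with parameter $\nu/8$, of the numbers
$$e_i(x)+\nu\big(1-|z_i(x)|^2\big),\qquad |z_i(x)|<2.$$
Some entry is at least $3\nu/4$. Entries with $|z_i|\ge1$ are at most $\nu/8$, so they do not contribute.

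If $v$ is any local psh potential of $S_1$, then $v+f_1$ is the regularized maximum of the smooth functions
$$F_i=v+e_i+\nu(1-|z_i|^2).$$
These satisfy $dd^cF_i\ge-C\nu\hat\omega(1)$. So $S_1+dd^cf_1$ is smooth and at least $-C\nu\hat\omega(1)$. Fix $\nu\le\frac12$ with $C\nu\le(2\Lambda)^{-1}$. This gives $|f_1|\le1$ and the required lower bound for (9).

The mass of $S_1$ in the charts is locally uniformly bounded. So the forms $dd^cF_i$ are uniformly bounded with all derivatives. The differences $F_i-F_j$ are uniformly bounded, and elliptic estimates then bound all their derivatives. The regularized maximum commutes with adding a common function to its entries. Hence $S_1+dd^cf_1$ is uniformly bounded with all derivatives. This proves the claim.

### Step 3: the limit

By (9), $\omega_\delta(0)\to S$ weakly. By Step 1, a subsequence of the flows $\omega_\delta(t)$ converges locally smoothly to a complete flow $\omega(t)$ satisfying the stated estimates.

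Integrating the two flow equations gives
$$\omega_\delta(t)-\omega_\delta(0)=\hat\omega(\delta+t)-\hat\omega(\delta)+dd^c\int_0^t\log\frac{\omega_\delta(s)^n}{\hat\omega(\delta+s)^n}\,ds.$$
By (8), the integral is bounded by $Ct$. In the limit,
$$\omega(t)-S=\hat\omega(t)-\hat S+dd^cw_t,\qquad |w_t|\le Ct.\tag{10}$$
So $\omega$ has trace $S$. This proves Theorem C. ∎

### Proof of Corollary D

A flow uniformly bi-Lipschitz to $\omega_E$ has trace bi-Lipschitz to $\pi^*\omega_{\mathcal C}$. Part 1 therefore follows from Theorems A and C.

For part 2, apply Theorem C with $\hat\omega(t)=\omega_E(1+t)$. The resulting estimates make the family $\omega^\lambda$, $0<\lambda\le1$, precompact in $C^\infty_{\rm loc}(M\times(0,\infty))$, with complete limits. Dilating (10) gives
$$\omega^\lambda(t)-\omega_0^\lambda=\omega_E(\lambda+t)-\omega_E(\lambda)+dd^cw_t^\lambda,\qquad |w_t^\lambda|\le Ct.$$

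If $\omega_0^{\lambda_j}\to S$, this identity shows that every subsequential limit of $\omega^{\lambda_j}$ has trace $S$. By Theorem A, the whole sequence converges.

Conversely, suppose the flows converge. The currents $\omega_0^{\lambda_j}$ have locally bounded mass, and each subsequential limit equals the trace of the limit flow. So they converge as well. ∎

## 7. Arbitrary currents: proof of Theorem E

By Theorem A, a solution on the universal cover is invariant under deck transformations. So we may assume that $M$ is Stein. Write $S=\theta+dd^c\varphi_0$ with $\theta$ smooth and closed.

### Approximating flows

Let $\rho\ge0$ be a smooth strictly psh exhaustion. Choose regular values $c_j\uparrow\infty$ and put $D_j=\{\rho<c_j\}$.

We use the regularization theorem of Błocki–Kołodziej [BK, Theorem 2]. On a relatively compact open set, a $\gamma$-psh function with zero Lelong numbers is a decreasing limit of smooth $(\gamma+\varepsilon_k\chi)$-psh functions, with $\varepsilon_k\to0$. Apply this with $\gamma=\theta-a\chi$, and add a small multiple of $\rho$. We obtain functions $f_j$, smooth near $\overline{D_j}$, with
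$$f_j\ge\varphi_0,\qquad \theta+dd^cf_j>a\chi,\qquad f_j\to\varphi_0\ \text{ in }L^1_{\rm loc}.$$

On $D_j$ put
$$b_j=-\log(1-\rho/c_j)\ge0,\qquad \omega_j(0)=\theta+dd^c(f_j+b_j).$$
Note that $b_j\to0$ locally uniformly. As in Cheng–Yau [CY], $\omega_j(0)$ is complete and has bounded geometry, and $\rho$ has bounded covariant derivatives. The form $(c_j-\rho)^{n+1}\omega_j(0)^n$ extends to a smooth volume form on $\overline{D_j}$. Hence $-\operatorname{Ric}(\omega_j(0))-(n+1)dd^cb_j$ is smooth on $\overline{D_j}$, and
$$-\operatorname{Ric}(\omega_j(0))+A_j\,dd^c\rho\ge0$$
for some constant $A_j$.

By Lott–Zhang [LZ, Theorem 4.1], the bounded-curvature flow from a complete bounded-curvature metric $\omega_0$ exists on $[0,T)$ provided that $\omega_0-T\operatorname{Ric}(\omega_0)+dd^cF$ is uniformly equivalent to $\omega_0$ for some $F$ bounded with all its covariant derivatives. Taking $F=TA_j\rho$, we obtain immortal complete flows $\omega_j(t)$ on $D_j$.

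The Schwarz inequality, in Royden's form [Ro], gives $\Box\log Q\le-\kappa Q/2$ for $Q=\operatorname{tr}_{\omega_j}\chi$. The function $Q$ is bounded on compact time intervals. Apply Lemma 1(b) to $\log Q+\log(a/n+\kappa t/2)$, starting from a small positive time if $a=0$. This gives
$$\omega_j(t)\ge\Big(\frac an+\frac{\kappa t}2\Big)\chi.\tag{11}$$

### Local estimates

Fix $T'<\infty$ and a relatively compact coordinate ball $B_2$. Let $u_0$ be the local potential of $S$ corresponding to $\varphi_0$. For large $j$, let $u_j$ be the local potential of $\omega_j$ with initial value corresponding to $f_j+b_j$. Then $u_j(0)\ge u_0$ and $u_j(0)\to u_0$ in $L^1(B_2)$. In particular, $u_j(0)\le C$ on $B_1$.

For $A$ large, the function
$$C+At-(n+1)(1+t)\log(1-|z|^2)$$
is a strict supersolution on $B_1\times[0,T']$ that blows up on $\partial B_1$. By (11), the eigenvalues of $dd^cu_j$ are at least $ct$ for some $c>0$, so $\dot u_j\ge n\log(ct)$. Therefore
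$$u_0+n\int_0^t\log(cs)\,ds\le u_j(t)\le C\quad\text{on }B_{3/4}\times[0,T'].\tag{12}$$

By (2) and (12), $\dot u_j\le(C-u_0)/t$. The lower bound on the eigenvalues then gives
$$0\le\sum_k(u_j)_{k\bar k}\le Ct^{1-n}e^{(C-u_0)/t}.$$
Since $u_0$ has zero Lelong numbers, Skoda's integrability theorem shows that the right side lies in $L^p(B_{3/4})$ for every $p<\infty$.

Elliptic estimates and (12) now bound $u_j$ uniformly on $B_{1/2}\times[t_0,T']$, for each $t_0>0$. Inequality (1), applied between the times $t/2$ and $t$, bounds $\dot u_j$ from above for $t\ge2t_0$. Together with (11), this shows that the metrics $\omega_j$ are uniformly equivalent to the Euclidean metric there.

By the interior estimates, a subsequence of the potentials converges locally smoothly on $M\times(0,\infty)$. The limit defines a flow $\omega(t)$, which is complete by (11).

### The trace

Let $u=\lim u_j$, and let $\tilde u_0$ be its initial value from Proposition 2. By (12), $\tilde u_0\ge u_0$.

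For a nonnegative $\zeta\in C_c^\infty(B_{1/2})$ of integral one, (3) and (12) give $\frac d{dt}\int\zeta u_j\le C$. Hence
$$\int\zeta u(t)\le\int\zeta u_0+Ct.$$
So $\tilde u_0=u_0$, and $\omega$ has trace $S$. The remaining assertions follow from Theorem A. ∎

## References

[BK] Z. Błocki, S. Kołodziej, *On regularization of plurisubharmonic functions on manifolds*, Proc. Amer. Math. Soc. 135 (2007).

[C1] L. Chen, *Uniqueness of asymptotically conical Kähler–Ricci flow*, arXiv:2505.00167.

[C2] L. Chen, *Asymptotic profiles and non-trivial breathers in Kähler–Ricci flow*, arXiv:2606.08837.

[CD] R. Conlon, A. Deruelle, *Expanding Kähler–Ricci solitons coming out of Kähler cones*, J. Differential Geom. 115 (2020).

[CDS] R. Conlon, A. Deruelle, S. Sun, *Classification results for expanding and shrinking gradient Kähler–Ricci solitons*, Geom. Topol. 28 (2024).

[Ch] B.-L. Chen, *Strong uniqueness of the Ricci flow*, J. Differential Geom. 82 (2009).

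[CHL] L. Chen, M. Hallgren, L. Lavoyer, *Expanding soliton models for Kähler–Ricci flow near conical singularities*, arXiv:2604.04223.

[CL] A. Chau, M.-C. Lee, *The Kähler–Ricci flow around complete bounded curvature Kähler metrics*, Trans. Amer. Math. Soc. 373 (2020).

[CY] S.-Y. Cheng, S.-T. Yau, *On the existence of a complete Kähler metric on non-compact complex manifolds and the regularity of Fefferman's equation*, Comm. Pure Appl. Math. 33 (1980).

[CZ] B.-L. Chen, X.-P. Zhu, *Uniqueness of the Ricci flow on complete noncompact manifolds*, J. Differential Geom. 74 (2006).

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*.

[DL] E. Di Nezza, C. H. Lu, *Uniqueness and short time regularity of the weak Kähler–Ricci flow*, arXiv:1411.7958.

[FIK] M. Feldman, T. Ilmanen, D. Knopf, *Rotationally symmetric shrinking and expanding gradient Kähler–Ricci solitons*, J. Differential Geom. 65 (2003).

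[GLS] H. Ge, A. Lin, L. Shen, *The Kähler–Ricci flow on pseudoconvex domains*, arXiv:1803.07761.

[GZ] V. Guedj, A. Zeriahi, *Regularizing properties of the twisted Kähler–Ricci flow*, arXiv:1306.4089.

[HLT] S. Huang, M.-C. Lee, L.-F. Tam, *Instantaneously complete Chern–Ricci flow and Kähler–Einstein metrics*, arXiv:1902.04017.

[Hö] L. Hörmander, *Notions of Convexity*, Birkhäuser, 1994.

[HP] S. Huang, Z. Peng, *Pseudolocality and strong uniqueness for complete Ricci flows*, arXiv:2610.18364.

[Le] M.-C. Lee, *Uniqueness of Ricci flow with scaling invariant estimates*, preprint, 2025.

[LZ] J. Lott, Z. Zhang, *Ricci flow on quasiprojective manifolds*, Duke Math. J. 156 (2011).

[Pe] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[Ro] H. Royden, *The Ahlfors–Schwarz lemma in several complex variables*, Comment. Math. Helv. 55 (1980).

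[Sh] W.-X. Shi, *Ricci flow and the uniformization on complete noncompact Kähler manifolds*, J. Differential Geom. 45 (1997).

[SU] *Strong uniqueness for instantaneously complete Chern–Ricci flow*, arXiv:2610.08233.

[SW] M. Sherman, B. Weinkove, *Interior derivative estimates for the Kähler–Ricci flow*, Pacific J. Math. 257 (2012).

[To] P. Topping, *Uniqueness of instantaneously complete Ricci flows*, Geom. Topol. 19 (2015).

[TY] P. Topping, H. Yin, *Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces*, arXiv:2306.08398.

[WZ] H. Wondo, Z. Zhang, *Independence of singularity type for numerically effective Kähler–Ricci flows*, Geom. Topol. 29 (2025).
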